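\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\En{\mathcal E}
\def\HH{\mathcal H}
\def\BB{\mathcal B}
\def\XX{\mathcal X}
\def\FF{\mathcal F}
\def\Tr{\mathsf T}
\def\dd{\mathsf d}
\def\lec{\lesssim}
\def\eps{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Stochastic wave maps with finite energy data]{Global strong solutions of the stochastic wave map equation with finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-critical stochastic wave map equation from $\RR^{1+2}$ into an arbitrary compact manifold. For all finite energy data we construct a global probabilistically strong solution. It is pathwise unique in the natural critical class, and it has finitely many singular times in each bounded interval. We also treat data of locally finite energy and spatially homogeneous noise.
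\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\RR^d$ be a smooth compact manifold without boundary. This paper concerns the Cauchy problem for stochastic wave maps $u\colon[0,\infty)\times\RR^2\to M$,
\begin{equation}\label{SWM}
\begin{split}
&\Box u=\Gamma(u)(\partial^\alpha u,\partial_\alpha u)+f(x,u,\partial u)+\sigma(x,u)\dot W,\\
&(u,\partial_tu)|_{t=0}=(u_{\rm in},v_{\rm in}).
\end{split}
\end{equation}
Here $\Box=\partial^\alpha\partial_\alpha=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. The tensor $\Gamma$ is the second fundamental form of $M$, and $\sigma\dot W=\sum_n\sigma_n\dot W_n$ is an It\^o noise. The drift is $f(x,p,q)=f_*(x,p)+f^\alpha(x,p)q_\alpha$. The coefficients are smooth on $\RR^2\times\RR^d$ and satisfy
\begin{align}
&|D^\beta f^\alpha(x,p)|\le C_\beta,\qquad |D^\beta f_*(x,p)|+\|D^\beta\sigma(x,p)\|_{\ell^2}\le C_\beta\,\rho(x),\qquad|\beta|\ge0,\label{A1}\\
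&f(x,p,q),\ \sigma_n(x,p)\in T_pM\quad\text{when }p\in M\text{ and }q_0,q_1,q_2\in T_pM,\label{A2}
\end{align}
where $\rho\in L^1\cap L^\infty(\RR^2)$. In the last section we also allow $\rho\equiv1$.

We prove that \eqref{SWM} has a unique global probabilistically strong solution for every target and all data of finite energy. The solution is continuous in the energy space except at a discrete set of times, and at each of these it loses a definite amount of energy.

The energy $\En(t)=\|\partial u(t)\|_{L^2}^2$ is invariant under the scaling $u(\lambda t,\lambda x)$, so it is the critical quantity. When $f=\sigma=0$, global weak solutions were found by Shatah~\cite{Sh} for spheres, by Freire~\cite{F} for homogeneous spaces, and by M\"uller and Struwe~\cite{MS} for general targets. Uniqueness at the energy level needs much finer tools. Tataru~\cite{Ta1} introduced null frame spaces and solved the problem in the critical Besov space. Tao~\cite{Tao} added a gauge transformation and proved small energy regularity for spheres. Tataru~\cite{Ta2} then obtained well-posedness in the energy space for general targets, and Sterbenz and Tataru~\cite{ST1,ST2} developed the large data theory. Singularities do form when $M=\mathbb S^2$; see \cite{KST,RS,RR}.

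The stochastic equation was introduced by Brze\'zniak and Ondrej\'at. In one space dimension they proved global existence and uniqueness of strong solutions~\cite{BO1}, as well as existence of weak solutions in the energy space~\cite{BO2}; see \cite{BGOR,BJR} for later results in this dimension. The closest work to ours is~\cite{BO3}. It gives global martingale solutions in every dimension when $M$ is a compact homogeneous space. The construction is by compactness and uses the symmetries of $M$. It yields neither uniqueness nor solutions on a given stochastic basis. To our knowledge, both questions have remained open for finite energy data in two dimensions, and no global solutions of any kind were available there for general targets. For the harmonic map heat flow, solutions of the type we construct are due to Struwe~\cite{St}, and to Hocquet~\cite{H} in the stochastic case.

There are two obstacles. First, white noise misses the space $N$, in which the nonlinearity is estimated, by a logarithm. Second, the solution map is not Lipschitz in the energy norm, so a contraction argument is not available. We split the noise as $\Box\Psi+H$, where $H\in L^1_tL^2_x$, and where $\Psi$ lies in the solution space $S$ because martingales belong to the endpoint Besov class $B^{1/2}_{2,\infty}$ in time. We then prove a single pathwise estimate for the difference of two solutions, slightly below the energy regularity. Estimates at this regularity go back to~\cite{Ta2}, and our gauge is a variant of the one in~\cite{Tao}. Here the gauge has to be built from a different regularization of $\Psi$ at each frequency. All a priori bounds follow by comparing a solution with its translates, a device familiar from scalar conservation laws.

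Large data are handled as a small critical part plus a large regular part, in the manner of Calder\'on~\cite{C}. For the stochastic Navier--Stokes equations this was done by Ayd\i n, Kukavica, and Xu~\cite{AKX}. As in that paper and the work of Kukavica and Xu on which it builds, we obtain a positive existence time as the limit of decreasing stopping times attached to a summable sequence of differences. The resulting lifespan depends on the data only through the energy and a frequency tail. This is what allows us to restart the solution after a singularity.

Two restrictions should be noted. In contrast with~\cite{BO3}, our $\sigma$ is smooth in $x$ and does not depend on $\partial u$. Also, uniqueness is proved among solutions which lie in $S$ immediately after each time, and not among all weak solutions.

Section~\ref{sec2} states the main theorem and the estimates that we quote. Section~\ref{sec3} is deterministic and treats the difference equation. The main theorem is proved in Section~\ref{sec4}. Section~\ref{sec5} covers locally finite energy data and locates the singular points.

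\section{Preliminaries and the main result}\label{sec2}

Let $(\Omega,\FF,(\FF_t),\PP)$ satisfy the usual conditions and carry independent Brownian motions $W_n$. Norms of $\sigma$ are Hilbert--Schmidt norms. We write
\[
Q(a,b)=\partial^\alpha a\,\partial_\alpha b,\qquad u[t]=(u(t),\partial_tu(t)),\qquad \Tr_y\phi=\phi(t,x+y).
\]
For $p\in M$, extend $\Gamma(p)$ to $\RR^d\times\RR^d$ by projecting both arguments onto $T_pM$. Then extend it to a smooth, symmetric, compactly supported function of $p\in\RR^d$. Let $\Gamma_\ell(p)$ be the matrix of $X\mapsto\Gamma(p)(e_\ell,X)$. Summing over $\ell$, the nonlinearity is $\Gamma_\ell(u)Q(u^\ell,u)$. Since $\Gamma$ takes normal values,
\begin{equation}\label{normal}
\Gamma_\ell(p)^TX=0,\qquad p\in M,\ X\in T_pM.
\end{equation}

Let $P_k$, $k\in\ZZ$, be the Littlewood--Paley projections in $x$, with nonnegative symbols supported in $2^{k-1}\le|\xi|\le2^{k+1}$. Let $P^t_\mu$ be the corresponding projections in $t$. Subscripts denote inhomogeneous blocks:
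\[
\phi_0=P_{\le0}\phi,\qquad \phi_k=P_k\phi\quad(k\ge1),\qquad \phi_{\le k}=P_{\le k}\phi.
\]
For a compact interval $I$, we denote by $S=S[I]$ and $N=N[I]$ the spaces of Tataru and Tao, in the version of~\cite{ST1}.

The energy space $\XX$ consists of the pairs $(u,v)$ with $\nabla u,v\in L^2(\RR^2)$ such that $u\in M$ and $v\in T_uM$ almost everywhere. A \emph{solution} of \eqref{SWM} is an adapted process such that, almost surely, $u[t]\in\XX$ for all $t$, the function $\partial u$ is weakly continuous in $L^2$, and
\begin{equation}\label{weak}
\begin{split}
(\partial_tu(t),\varphi)=(v_{\rm in},\varphi)&+\int_0^t\Bigl(\bigl(\Gamma_\ell(u)Q(u^\ell,u)+f,\varphi\bigr)-(\nabla u,\nabla\varphi)\Bigr)ds\\
&+\int_0^t(\sigma(\cdot,u),\varphi)\,dW
\end{split}
\end{equation}
for all $\varphi\in C_c^\infty$, with $u(0)=u_{\rm in}$. A path is \emph{admissible} if for every $t$ other than the right endpoint of its interval of definition there is $t'>t$ with $u\in S[t,t']$. A solution is admissible if almost all its paths are. We shall see that solutions with $\partial u\in C_tH^2$ are admissible.

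\begin{Theorem}[A global solution with finite energy data]\label{T1}
Assume \eqref{A1}--\eqref{A2} with $\rho\in L^1\cap L^\infty$, and let $(u_{\rm in},v_{\rm in})$ be $\FF_0$-measurable with values in $\XX$. Then \eqref{SWM} has an admissible solution $u$ on $[0,\infty)$. Every admissible solution with the same data on a stochastic interval $[0,\tau]$ coincides with $u$.

Let $\Sigma$ be the set of times at which $\partial u$ is not continuous in $L^2$. Almost surely, $\Sigma$ has finitely many points in each bounded interval, and the following hold.
\begin{enumerate}
\item[(i)] We have $u\in S[a,b]$ whenever $(a,b]\cap\Sigma=\emptyset$.
\item[(ii)] For all $t\ge0$,
\begin{equation}\label{energy}
\En(t)+\sum_{s\in\Sigma,\,s\le t}\mathsf e_s=\En(0)+\int_0^t\bigl(2(\partial_tu,f)+\|\sigma\|_{L^2}^2\bigr)ds+2\int_0^t(\partial_tu,\sigma)\,dW,
\end{equation}
where
\begin{equation}\label{quantum}
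\mathsf e_s=\lim_{r\uparrow s}\|\partial u(r)-\partial u(s)\|_{L^2}^2\ge\tfrac14\,\eta\bigl(\En(s-)+1\bigr)^2,\qquad s\in\Sigma .
\end{equation}
The function $\eta\colon[1,\infty)\to(0,1]$ is nonincreasing and depends only on $M$.
\item[(iii)] If $\partial u(0)\in H^2$, then $\partial u\in C([0,\inf\Sigma);H^2)$.
\end{enumerate}
\end{Theorem}

The proof is given in Section~\ref{sec4}. It uses $S$ and $N$ only through the following lemma.

\begin{Lemma}[{\cite[Proposition~2.3 and Section~5]{ST1}}]\label{LST}
The spaces $S$ and $N$ are invariant under translations, and $S$ is invariant under dyadic scaling. There is $\kappa\in(0,1)$ such that the following hold uniformly in $I$.

\emph{(i)} We have $\|\phi\|_S^2\sim\|\phi\|_{L^\infty}^2+\sum_k\|P_k\phi\|_S^2$ and $\|F\|_N^2\sim\sum_k\|P_kF\|_N^2\lec\|F\|_{L^1L^2}^2$. For adjacent intervals, $\|\phi\|_{S[I\cup J]}\lec\|\phi\|_{S[I]}+\|\phi\|_{S[J]}$. For $t_0\in I$,
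\begin{equation}\label{lin}
\begin{split}
\|\partial P_k\phi\|_{L^\infty L^2}+2^{-4k/5}\|\partial P_k\phi\|_{L^5L^\infty}&\lec\|P_k\phi\|_S\\
&\lec\|\partial P_k\phi(t_0)\|_{L^2}+\|\Box P_k\phi\|_N .
\end{split}
\end{equation}

\emph{(ii)} The space $S$ is a Banach algebra, and
\begin{align}
\|P_k(a\,P_lb)\|_S&\lec2^{-\kappa(l-k)_+}\|a\|_S\|P_lb\|_S,\label{SS}\\
\|P_k(a\,P_lF)\|_N&\lec\|a\|_S\|P_lF\|_N\qquad\text{if }|k-l|\le5,\label{SN1}\\
\|P_k(P_na\,P_lF)\|_N&\lec2^{-\kappa(k-l)_+}\|P_na\|_S\|P_lF\|_N.\label{SN2}
\end{align}

\emph{(iii)} For $j\le l$,
\begin{align}
\|P_kQ(P_jb,P_lc)\|_N&\lec2^{-\kappa|l-k|}\|P_jb\|_S\|P_lc\|_S,\label{bi}\\
\|P_k(P_na\,Q(P_jb,P_lc))\|_N&\lec2^{-\kappa|\max(n,l)-k|-\kappa(n-j)_+}\|P_na\|_S\|P_jb\|_S\|P_lc\|_S.\label{tri}
\end{align}

\emph{(iv)} If $G$ and all its derivatives are bounded and $\|\phi\|_S\le R$, then $\|G(\phi)\|_S\le C_R$. If also $\|P_k\phi\|_S\le c_k$, where $2^{-\kappa}\le c_{k+1}/c_k\le2^\kappa$, then $\|P_kG(\phi)\|_S\le C_Rc_k$.

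\emph{(v)} If $\phi$ is defined for all times and $P_k\phi$ has only time frequencies $|\tau|\ge2^{k+5}$, then
\[
\|P_k\phi\|_S\lec\|\partial P_k\phi\|_{L^\infty L^2}+\sup_\mu2^{\mu/2}\|P_\mu^t\partial P_k\phi\|_{L^2L^2}.
\]
\end{Lemma}

Part (v) is read off from the definition. The norm of $P_k\phi$ consists of the energy norm, the $X^{0,1/2}_\infty$ norm of $\partial P_k\phi$, Strichartz norms, and null frame norms. The last involve only modulations below $2^k$, so they vanish in (v), and the Strichartz norms follow from Bernstein's inequality. The other estimates are stated in~\cite{ST1} for smooth functions. They extend to the functions used here by mollification, since the null frame norms converge and the remaining norms are lower semicontinuous.

By (i) and Bernstein's inequality, for $|I|\le1$,
\begin{equation}\label{lin0}
\|\phi_0\|_S\lec\|\phi_0(t_0)\|_{L^\infty}+\|\partial\phi_0(t_0)\|_{L^2}+\|\Box\phi_0\|_N.
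\end{equation}
Summing over $k\le0$ shows that \eqref{SS} and \eqref{tri} remain valid with the output block $(\cdot)_0$ in place of $P_k$, when the inputs have positive indices. We decrease $\kappa$ finitely many times without renaming it, and we set $\delta=\kappa/100$ for its final value.

\section{The difference equation}\label{sec3}

For $s>0$, let $\HH^s$ be the Hilbert space with $\|g\|_{\HH^s}^2=\int(|\xi|^{-1}+|\xi|^{2s})|\hat g|^2d\xi$. Given $Z\in C(I;\HH^s)$, let $Z^I$ be its continuous extension by constants to $\RR$, and set
\[
[Z]_s=[Z]_{s,I}=\osc_IZ+\sup_{h>0}h^{-1/2}\|Z^I(\cdot+h)-Z^I\|_{L^2(\RR;\HH^s)}.
\]
Note that $[Z]_{s,J}\le3[Z]_{s,I}$ for $J\subset I$. We study
\begin{equation}\label{det}
\Box u=\Gamma_\ell(u)Q(u^\ell,u)+F+\partial_tZ\qquad\text{on }I=[t_0,t_1].
\end{equation}
It is always understood that $u[t]\in\XX$, that $\partial u$ is weakly continuous in $L^2$, that $F\in L^1L^2$, and that $[Z]_{3/4}<\infty$. Differences are measured in the norms
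\[
\|\psi\|_Y=\sup_{k\ge0}2^{-\delta k}\|\psi_k\|_S,\qquad\|g\|_\BB=\sup_{k\ge0}2^{-\delta k}\|g_k\|_{L^2},\qquad|\psi(t)|_*=\|\psi(t)\|_{L^2}+\|\partial\psi(t)\|_\BB .
\]
For $|I|\le1$ we have $\sup_I|\psi(t)|_*\lec\|\psi(t_0)\|_{L^2}+\|\psi\|_Y$. The goal of the section is the following statement.

\begin{Proposition}[Estimates for large data]\label{P1}
There is a nonincreasing function $\eta\colon[1,\infty)\to(0,1]$, depending only on $M$, such that for all $E\ge1$ and all integers $K\ge0$ there are $\gamma\in(0,1)$ and $C$ with the following property. Call an admissible solution of \eqref{det} with $F=f(x,u,\partial u)$ \emph{$(E,K)$-controlled} if
\begin{equation}\label{control}
\En(t_0)\le E,\qquad\|P_{>K}\partial u(t_0)\|_{L^2}\le\eta(E),\qquad|I|+[Z]_{3/4,I}\le\gamma.
\end{equation}
Every such solution satisfies $\|u\|_{S[I]}\le C$ and
\begin{equation}\label{env}
\|u_k\|_S\le C\sum_{j\ge1}\omega_{k-j}\|\partial u_j(t_0)\|_{L^2}+C2^{-(s-\frac12-\delta)k}\bigl(1+[Z]_s\bigr)
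\end{equation}
for $k\ge1$ and $3/4\le s\le3/2$, where $\omega_n=\min(2^{\delta n},2^{-(1-\delta)n})$. Any two such solutions on $I$ satisfy
\begin{equation}\label{lip}
\|u-u'\|_Y+\sup_{t\in I}|(u-u')(t)|_*\le C\bigl(|(u-u')(t_0)|_*+[Z-Z']_{1/2}\bigr).
\end{equation}
\end{Proposition}

We first remove the part of the forcing that does not belong to $N$.

\begin{Lemma}[Splitting of the noise]\label{Lsplit}
Let $|I|\le1$ and $s\in\{1/2,3/4\}$, and set $z_k=\min(2^{k/2},2^{-sk})[Z]_s$. There are $\Psi$ and $H$, linear in $Z$ and independent of $s$, such that $\partial_tZ=\Box\Psi+H$ on $I$ and
\begin{equation}\label{split1}
\|P_k\Psi\|_S\lec z_k,\qquad\|\Psi\|_{L^\infty}\lec[Z]_s,\qquad\|P_kH\|_{L^1L^2}\lec2^{k_+/2}z_k,\qquad k\in\ZZ.
\end{equation}
For $j\ge1$, the function $\Psi^{(j)}=P^t_{\le j}\Psi$ obeys the same bounds as $\Psi$, and
\begin{equation}\label{split2}
\|\Psi-\Psi^{(j)}\|_{L^1L^\infty}\lec2^{-5j/4}[Z]_{3/4},\qquad\|\Box\Psi^{(j)}\|_{L^1L^\infty}\lec2^{3j/4}[Z]_{3/4}.
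\end{equation}
\end{Lemma}

\begin{proof}
The kernels of $P^t_\mu$ and $P^t_{>\mu}$ have mean zero. Hence
\[
\|P^t_\mu P_kZ^I\|_{L^2L^2}\lec2^{-\mu/2}z_k,\qquad\|P^t_{>\mu}P_kZ^I\|_{L^\infty L^2}\lec z_k .
\]
Define
\[
\Psi=\sum_{k\in\ZZ}\partial_t^{-1}P^t_{>k_++10}P_kZ^I,\qquad H=\Delta\Psi+\sum_{k\in\ZZ}\partial_tP^t_{\le k_++10}P_kZ^I .
\]
The bounds on $\Psi$ and $\Psi^{(j)}$ follow from Lemma~\ref{LST}(v) and Bernstein's inequality. Summing over time frequencies, we get $\|P_kH\|_{L^2L^2}\lec(2^{2k-3k_+/2}+2^{k_+/2})z_k$. In the same way, the two functions in \eqref{split2} are bounded in $L^2L^\infty$ by $C\sum_k2^kz_k2^{-\frac32\max(j,k)}$ and $C\sum_{k\le j}2^kz_k2^{j/2}$, respectively. Since $|I|\le1$, the lemma follows.
\end{proof}

If $u$ solves \eqref{det}, then
\begin{equation}\label{phi}
\Box(u-\Psi)=\Gamma_\ell(u)Q(u^\ell,u)+F+H .
\end{equation}
The first term on the right lies in $L^\infty L^1$. By Bernstein's inequality, \eqref{lin}, and \eqref{lin0}, for $J=[t',t'']\subset I$ and $k\ge0$ we have
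\begin{equation}\label{triv}
\|u_k\|_{S[J]}\lec\mathbf 1_{k=0}+\|\partial u_k(t')\|_{L^2}+2^k|J|\sup_J\En+\|F_k\|_{L^1(J;L^2)}+2^{-k/4}[Z]_{3/4,I}.
\end{equation}
Each $\partial u_k$ is continuous in $L^2$, so a solution in $S[I]$ has $\partial u\in C(I;L^2)$. Also, if $\partial u\in C(I;H^2)$, then the right side of \eqref{phi} is in $L^1L^2$, and therefore $u\in S[I]$.

\begin{Lemma}[Summed trilinear estimates]\label{Ltri}
Let $|I|\le1$. For $k\ge0$ and $0\le j\le l$,
\begin{equation}\label{tri1}
\|(a\,Q(b_j,c_l))_k\|_N\lec2^{-\kappa|k-l|}\|a\|_S\|b_j\|_S\|c_l\|_S,
\end{equation}
with an additional factor $|I|$ on the right if $j=0$. For $1\le j\le k-10$,
\begin{equation}\label{tri2}
\|\chi_k\,P_{\le j}(a\,Q(b,c))\|_N\lec2^{-\kappa(k-j)}\|\chi_k\|_S\|a\|_S\|b\|_S\|c\|_S .
\end{equation}
\end{Lemma}

\begin{proof}
We normalize all $S$ norms to one. Let $X_{il}=a\,Q(P_ib,P_lc)$ for integers $i\le l$. We claim that
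\begin{equation}\label{tri3}
\|P_rX_{il}\|_N\lec2^{-\kappa|r-l|},\qquad r\in\ZZ.
\end{equation}
For the part $P_{<r-10}a$ of $a$, use \eqref{SN1} and \eqref{bi}. For $P_na$ with $n\ge r-10$, use \eqref{tri}. If $l\ge r-20$, the sum over $n$ is at most $C(1+|l-r|)2^{-\kappa|l-r|}$. If $l<r-20$, only $|n-r|\le3$ contributes, and then $2^{-\kappa(n-i)}\lec2^{-\kappa(r-l)}$. This proves \eqref{tri3}, and hence \eqref{tri1} for $j\ge1$.

For $j=0$ we estimate in $L^1L^2$, using $\|\partial b_0\|_{L^\infty}\lec1$. The case $|k-l|\le5$ is immediate. If $k<l-5$, only frequencies $\sim2^l$ of $a$ occur, and Bernstein's inequality gives $2^{k-l}|I|$. If $k>l+5$, only frequencies $\sim2^k$ of $a$ occur, and $\|\partial c_l\|_{L^\infty}\lec2^l$ gives $2^{l-k}|I|$.

For \eqref{tri2} it suffices, by symmetry, to sum $\chi_kP_rX_{il}$ over $r\le j$ and $i\le l$. This function has frequency $\sim2^k$. By \eqref{SN2} and \eqref{tri3},
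\begin{equation}\label{tri4}
\|\chi_kP_rX_{il}\|_N\lec2^{-\kappa(k-r)}2^{-\kappa|r-l|}.
\end{equation}
For $i\le k$ there is a second bound. Write $P_r$ as an average of translations $\Tr_y$, and treat $\chi_k\Tr_ya$ as the undifferentiated factor. By \eqref{SS}, its $n$-th dyadic piece has norm at most $C2^{-\kappa(k-n)_+}$. So \eqref{tri} gives
\[
\|\chi_kP_rX_{il}\|_N\lec\sum_n2^{-\kappa(k-n)_+}2^{-\kappa(n-i)_+}\lec2^{-\kappa(k-i)/2}.
\]
For $i\le k$ we take the geometric mean of the two bounds. For the at most $|l-r|$ values $k<i\le l$ we use \eqref{tri4}. The sum is at most $C2^{-\kappa(k-j)/2}$.
\end{proof}

The next lemma is the main estimate of the paper.

\begin{Lemma}[The difference estimate]\label{Ldiff}
For every $R\ge1$ there are $\eps\in(0,1)$ and $C_R$, depending only on $R$ and $M$, with the following property. Suppose that $(u,F,Z)$ and $(u',F',Z')$ solve \eqref{det} on $I$, and that each satisfies
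\begin{equation}\label{small}
\|u\|_S\le R,\qquad\|F\|_{L^1L^2}\le1,\qquad|I|+[Z]_{3/4}+\Bigl(\sum_{j\ge1}\|u_j\|_S^2\Bigr)^{1/2}\le\eps .
\end{equation}
Then $\psi=u-u'$ obeys
\begin{equation}\label{diff}
\|\psi\|_Y+\sup_I|\psi(t)|_*\le C_R\bigl(|\psi(t_0)|_*+\|F-F'\|_{L^1\BB}+[Z-Z']_{1/2}\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Implicit constants depend only on $R$ and $M$. Set
\[
b=u+u',\qquad\dd=\|\psi\|_Y<\infty,\qquad\zeta=[Z-Z']_{1/2}.
\]
An integer $m\ge20$ will be chosen at the end. We call $G$ \emph{negligible} if $\|G_k\|_N\lec m\eps2^{\delta k}\dd$ for all $k\ge0$. The dyadic expansions below converge in $L^1_{t,x}$, and hence in $L^1L^2$ after localization in frequency.

\emph{Step 1: antisymmetry.} Let $D_\ell=\Gamma_\ell(u)-\Gamma_\ell(u')$ and $\Omega_\ell=\Gamma_\ell-\Gamma_\ell^T$. By \eqref{normal}, we have $\Gamma_\ell(u)^T\partial\psi=-D_\ell^T\partial u'$. Using also the symmetry of $\Gamma$, the difference of the two nonlinearities is
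\begin{equation}\label{alg}
\Omega_\ell(u)Q(b^\ell,\psi)+D_\ell\,Q(u'^\ell,u')-D_\ell^T\,Q(b^\ell,u').
\end{equation}
From now on we omit the index $\ell$. We have $D=G(u,u')\psi$ with $G$ smooth. Thus $\|D\|_Y\lec\dd$, by Lemma~\ref{LST}(iv) and \eqref{SS}.

\emph{Step 2: the last two terms of \eqref{alg} are negligible.} Consider $(D\,Q(g_j,h_l))_k$ with $0\le j\le l$, where $g$ and $h$ are components of $b$ or $u'$. Since $\|D_{\le j}\|_S\lec2^{\delta j}\dd$, the part $D_{\le j}$ contributes $\eps2^{-\kappa|k-l|}2^{\delta j}\dd$ by \eqref{tri1}. The factor $\eps$ comes from $g_j$ if $j\ge1$, and from $|I|$ if $j=0$. For $n>j\ge1$, the part $D_n$ contributes
\[
\eps\,2^{-\kappa|\max(n,l)-k|}2^{-\kappa(n-j)}2^{\delta n}\dd
\]
by \eqref{tri}. For $n>j=0$, it vanishes unless $n\le\max(k,l)+5$, and it contributes $\eps2^{-\kappa|k-l|}2^{\delta n}\dd$ by \eqref{tri1}. Each of the three bounds sums to $C\eps2^{\delta k}\dd$.

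\emph{Step 3: the first term of \eqref{alg}.} Let $a=\Omega(u)$, and expand the term into the pieces $a\,Q(b_j,\psi_l)$. By \eqref{tri1}, those with $j=0$ or $j>l-m$ have a negligible sum. For $1\le j\le l-m$ and $n>j$, estimate \eqref{tri} gives
\[
\|(a_nQ(b_j,\psi_l))_k\|_N\lec2^{-\kappa(l-k)_+}2^{\delta l}\dd\cdot2^{-\kappa(n-j)}\|a_n\|_S\|b_j\|_S .
\]
The sum is negligible, by Young's inequality in $(n,j)$ and \eqref{small}. There remain the pieces $a_{\le j}Q(b_j,\psi_l)$ with $1\le j\le l-m$. Only $|l-k|\le2$ contributes to the $k$-th block, and by \eqref{tri1} we may replace the restriction $j\le l-m$ with $j\le k-m$.

Next we move $P_k$ onto $\psi$. Write $P_k$ as an average of translations $\Tr_y$. For $g$ of frequency $\lec2^j$ we have $\|\Tr_yg-g\|_S\lec2^j|y|\|g\|_S$. Applying this to $a_{\le j}$ and $b_j$, and using \eqref{tri1}, the $j$-th commutator is bounded in $N$ by $C2^{j-k}\eps2^{\delta k}\dd$. Therefore, up to a negligible error, the $k$-th block of \eqref{alg} is
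\begin{equation}\label{para}
\sum_{j=1}^{k-m}a_{\le j}\,Q(b_j,\psi_k).
\end{equation}

\emph{Step 4: removal of the rough part.} Let $\Psi$ and $\Psi'$ be given by Lemma~\ref{Lsplit}, and set
\[
\chi=\psi-(\Psi-\Psi'),\qquad\beta=b-\Psi-\Psi',\qquad u^{(j)}=u-\Psi+\Psi^{(j)},\qquad a^{(j)}=P_{\le j}\Omega(u^{(j)}).
\]
We make three replacements in \eqref{para}. By \eqref{tri1} and \eqref{split1}, replacing $\psi_k$ with $\chi_k$ costs $Ck2^{-k/2}\zeta$ in $N$, and replacing $b_j$ with $\beta_j$ costs $C\eps\sum_j2^{-3j/4}\|\chi_k\|_S$. By \eqref{split2} and $\|\partial\beta_j\|_{L^\infty}\lec2^j$, replacing $a_{\le j}$ with $a^{(j)}$ costs $C\eps\sum_j2^{-j/4}\|\chi_k\|_S$ in $L^1L^2$. Since $\|\chi_k\|_S\lec2^{\delta k}\dd+\zeta$, equation \eqref{phi} yields
\begin{equation}\label{chi}
\begin{split}
&\Box\chi_k=\sum_{j=1}^{k-m}a^{(j)}Q(\beta_j,\chi_k)+G^k,\\
&\|G^k\|_N\lec2^{\delta k}\bigl(m\eps\dd+\|F-F'\|_{L^1\BB}+\zeta\bigr).
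\end{split}
\end{equation}
The matrices $a^{(j)}$ are antisymmetric and bounded in $S$. The numbers $\eps_j=\|\beta_j\|_S$, $j\ge1$, have $\ell^2$ norm at most $C\eps$. The functions $u^{(j)}$ have the common envelope $\sum_i2^{-\delta|r-i|}(\|P_iu\|_S+z_i)$. So Lemma~\ref{LST}(iv) provides a sequence $(c_r)_{r\in\ZZ}$ with $\|c\|_{\ell^2}\lec1$ such that $\|P_ra^{(j)}\|_S\le c_r$ for all $j$.

\emph{Step 5: the gauge.} Define the antisymmetric matrices $A_j=-\frac12a^{(j)}\beta_j$, and let
\[
U_{i,n}=(\Id+A_{i+1})\cdots(\Id+A_n),\qquad U_n=U_{0,n}.
\]
The frequencies of $U_{i,n}$ are at most $2^{n+3}$. Since $|(\Id+A_j)v|^2=|v|^2+|A_jv|^2$, we have $\|U_{i,n}\|_{L^\infty}\le2$ for small $\eps$. Moreover $U_{i,n}=\Id+\sum_{j=i+1}^nU_{i,j-1}A_j$, so \eqref{SS} gives
\[
\|P_rU_{i,n}\|_S\lec\sum_{j=i+1}^n2^{-\kappa|r-j|}\eps_j\|U_{i,j-1}\|_S .
\]
For small $\eps$, induction on $n$ shows that $\|U_{i,n}\|_S\lec1$. After enlarging $c$, we may assume that $\|P_rU_n\|_S\le c_r$ and $\eps_j\le c_j$. Finally,
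\[
U_nU_n^T-\Id=\sum_{j\le n}U_{j-1}A_jA_j^TU_{j-1}^T
\]
has $S$ norm at most $C\eps^2$. A Neumann series then gives $\|U_n^{-1}\|_S\lec1$.

Let $k>m$, $n=k-m$, and $w=U_n\chi_k$. Then $w$ has frequency $\sim2^k$, and
\[
\Box w=U_nG^k+V^\alpha\partial_\alpha\chi_k+(\Box U_n)\chi_k,\qquad V^\alpha=2\partial^\alpha U_n+U_n\sum_{j\le n}a^{(j)}\partial^\alpha\beta_j .
\]
The first term is bounded by \eqref{SN1}. For the second, we differentiate $U_n=\Id+\sum_jU_{j-1}A_j$ and obtain
\[
V^\alpha=\sum_{j\le n}\Bigl(2(\partial^\alpha U_{j-1})A_j-U_{j-1}(\partial^\alpha a^{(j)})\beta_j+\sum_{i=j}^nU_{i-1}A_ia^{(j)}\partial^\alpha\beta_j\Bigr).
\]
Hence $V^\alpha\partial_\alpha\chi_k$ is a sum, over $i\le n$ and $r\le i+5$, of boundedly many terms $g\,\beta_i\,Q(P_rh,\chi_k)$. In each of them $\|P_rh\|_S\lec c_r$, and $g$ is bounded in $S$ with frequencies below $2^{k-10}$. By \eqref{tri} and \eqref{SN1},
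\[
\|V^\alpha\partial_\alpha\chi_k\|_N\lec\sum_{r\le i+5}2^{-\kappa(i-r)}\eps_ic_r\|\chi_k\|_S\lec\eps\|\chi_k\|_S .
\]
For the third term, we use
\[
\Box U_n=\sum_{j\le n}\bigl(2Q(U_{j-1},A_j)+U_{j-1}\Box A_j\bigr)U_{j,n}
\]
and $-2\Box A_j=(\Box a^{(j)})\beta_j+2Q(a^{(j)},\beta_j)+a^{(j)}\Box\beta_j$. We compute $\Box\beta_j$ from \eqref{phi}, and $\Box a^{(j)}$ from the chain rule and
\[
\Box u^{(j)}=\Gamma(u)Q(u,u)+F+H+\Box\Psi^{(j)} .
\]
Up to factors that are bounded in $S$ and have frequencies below $2^{k-10}$, the $j$-th summand of $\Box U_n$ then consists of terms of two kinds.
\begin{itemize}
\item Terms $P_{\le j'}(g\,Q(h,h'))$ with $j'\le j+4$ and $g,h,h'$ bounded in $S$. Their products with $\chi_k$ are estimated by \eqref{tri2}.
\item Terms containing $F+H$, $F'+H'$, or $\Box\Psi^{(j)}$. These are bounded by $C2^j$ in $L^1L^\infty$, by Bernstein's inequality and \eqref{split2}. We pair this with $\|\chi_k\|_{L^\infty L^2}\lec2^{-k}\|\chi_k\|_S$.
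\end{itemize}
Thus $\|(\Box U_n)\chi_k\|_N\lec\sum_{j\le n}2^{-\kappa(k-j)}\|\chi_k\|_S\lec2^{-\kappa m}\|\chi_k\|_S$.

\emph{Step 6: conclusion.} We have $\|\partial U_n\|_{L^\infty}\lec2^n$, so \eqref{lin} gives
\[
\|\chi_k\|_S\lec\|w\|_S\lec\|\partial\chi_k(t_0)\|_{L^2}+\|G^k\|_N+(\eps+2^{-\kappa m})\|\chi_k\|_S .
\]
We fix $m$ large and take $\eps$ small, so that the last term is absorbed. For $k\le m$ the sum in \eqref{chi} is empty, and we apply \eqref{lin} or \eqref{lin0} directly. Altogether,
\[
\dd\lec|\psi(t_0)|_*+\|F-F'\|_{L^1\BB}+\zeta+m\eps\dd .
\]
Decreasing $\eps$ once more, we obtain \eqref{diff}.
\end{proof}

\begin{Lemma}[Bounds on the coefficients]\label{Lcoef}
Let $u[t],u'[t]\in\XX$ have energy at most $E$. Then, with $C$ depending on $E$,
\begin{align*}
&\|f(\cdot,u,\partial u)\|_{L^2}+\|\sigma(\cdot,u)\|_{\HH^1}\le C,\qquad\|\sigma(\cdot,u)\|_{\HH^{7/5}}\le C(1+\|\nabla u\|_{H^{2/5}}),\\
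&\|f(\cdot,u,\partial u)-f(\cdot,u',\partial u')\|_\BB+\|\sigma(\cdot,u)-\sigma(\cdot,u')\|_{\HH^{3/4}}\le C|u-u'|_* .
\end{align*}
\end{Lemma}

\begin{proof}
We use three elementary facts. First, $L^1\cap L^2\subset\dot H^{-1/2}$. Second, a scalar or $\ell^2$-valued function $g\in L^\infty$ with $\nabla g\in L^2+L^\infty$ is a multiplier on $H^s$ for $|s|<1$, and on $\BB$. This follows from the paraproduct decomposition and Bernstein's inequality. Third, $\|\psi q\|_\BB\lec|\psi|_*\|q\|_{L^2}$, because $\|\psi_{\le k}\|_{L^\infty}+2^k\|P_{>k}\psi\|_{L^2}\lec2^{\delta k}|\psi|_*$.

By \eqref{A1}, the difference of any coefficient at $u$ and at $u'$ has the form $g\,(u-u')$, with $g$ as in the second fact. For $\sigma$ we also have $|g|\lec\rho$. The claims follow from this and $\nabla(\sigma(x,u))=\sigma_x+\sigma_p\nabla u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
After the scaling $u(2^{-K}t,2^{-K}x)$ we may assume that $K=0$. This changes the constants in \eqref{A1} and the norms of $Z$, which will affect $\gamma$ and $C$ but not $\eta$. It suffices to treat integer $E$, since we may then pass to the running minimum of $\eta$.

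Let $R=C_0\sqrt E$, with $C_0=C_0(M)$ to be chosen, and let $\eps=\eps(R)$ be as in Lemma~\ref{Ldiff}. Suppose that on $I'=[t_0,t']$ we have
\begin{equation}\label{boot}
\|u\|_{S[I']}\le R,\qquad\Bigl(\sum_{j\ge1}\|u_j\|_{S[I']}^2\Bigr)^{1/2}\le\eps/2 .
\end{equation}
Then \eqref{small} holds on $I'$ for small $\gamma$. For two such solutions, Lemma~\ref{Lcoef} gives $\|F-F'\|_{L^1\BB}\le C\gamma\sup|\psi|_*$. This term is absorbed in \eqref{diff}, which proves \eqref{lip} on $I'$.

Next take $(u',F',Z')=\Tr_y(u,F,Z)$ with $|y|\le1$. The explicit dependence of $f$ on $x$ adds $C\gamma|y|$ to the bound on $F-F'$. Also, $[Z-\Tr_yZ]_{1/2}\lec|y|^{s-1/2}[Z]_s$. Hence
\begin{equation}\label{transl}
\|u-\Tr_yu\|_Y\le2C_R|(u-\Tr_yu)(t_0)|_*+C|y|^{s-1/2}(1+[Z]_s).
\end{equation}
Let $y_i=2^{-k-2}e_i$ for $i=1,2$. On the support of $P_k$ we have $\sum_i|e^{\mathrm i y_i\cdot\xi}-1|^2\sim1$. By translation invariance of $S$, it follows that
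\[
\|u_k\|_S\lec\sum_i\|(u-\Tr_{y_i}u)_k\|_S\le2^{\delta k}\sum_i\|u-\Tr_{y_i}u\|_Y .
\]
Moreover,
\[
2^{\delta k}|(u-\Tr_{y_i}u)(t_0)|_*\lec2^{-(1-\delta)k}\sqrt E+\sup_{j\ge1}\omega_{k-j}\|\partial u_j(t_0)\|_{L^2}.
\]
So \eqref{transl} gives \eqref{env} on $I'$, and the constant in front of the sum depends only on $R$ and $M$.

We now improve \eqref{boot}. We use \eqref{env} with $s=3/4$ for $k>k_0$, and \eqref{triv} for $k\le k_0$. This gives
\[
\Bigl(\sum_{k\ge1}\|u_k\|_S^2\Bigr)^{1/2}\le C(R,M)\eta+C2^{-k_0/5}+C(k_0)\gamma,\qquad\|u_0\|_S\le C(M)\sqrt E+C\gamma .
\]
Given $C_1=C_1(M)$, we choose $C_0$, $\eta$, $k_0$, and $\gamma$, in this order. Then \eqref{boot} holds with both right sides divided by $C_1$. The same improved bounds hold for the norms of the data at $t_0$.

Let $t^*$ be the supremum of the $t'$ for which \eqref{boot} holds, with $t^*=t_0$ if there is none. For each fixed $k$, apply \eqref{triv} on $[t',t^*]$ and let $t'\uparrow t^*$. We get
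\[
\|u_k\|_{S[t_0,t^*]}\lec\mathbf 1_{k=0}+\sup_{t'<t^*}\|u_k\|_{S[t_0,t']}+2^{-k/4}\gamma .
\]
Thus the improved bounds hold on $[t_0,t^*]$, up to a factor depending only on $M$. Suppose that $t^*<t_1$. By admissibility, $u\in S[t^*,t'']$ for some $t''>t^*$. On this interval, the blocks with $k>k_1$ have arbitrarily small square sum if $k_1$ is large. To the remaining blocks we apply \eqref{triv} on $[t^*,t^*+\theta]$, with $\theta$ small. If $C_1$ is large, we conclude that \eqref{boot} holds on $[t_0,t^*+\theta]$, which is a contradiction. Hence \eqref{boot} holds on $I$, and so do \eqref{env} and \eqref{lip}.
\end{proof}

\section{Regular approximations and the proof of Theorem~\ref{T1}}\label{sec4}

A solution of \eqref{SWM} solves \eqref{det} pathwise, with $F=f(x,u,\partial u)$ and $Z=\int_0^\cdot\sigma(\cdot,u)\,dW$. The time regularity of $Z$ that we need is known; see \cite{OV}. We include a short proof of the form used here.

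\begin{Lemma}[Time regularity of the noise]\label{Lmart}
Let $Z=\int_0^\cdot g\,dW$ take values in $\HH^s$. There is a random variable $\Lambda$ such that
\[
[Z]_{s,J}\le\Lambda|J|^{1/4}\quad\text{for all intervals }J\subset[0,1],\qquad\EE\Lambda\le C\,\EE\sup_{t\le1}\|g(t)\|_{\HH^s}.
\]
\end{Lemma}

\begin{proof}
Extend $Z$ by constants outside $[0,1]$, and let
\[
\Lambda(Z)=\sup_{t\ne t'}\frac{\|Z(t)-Z(t')\|}{|t-t'|^{1/4}}+\sup_{0<h\le1}h^{-1/2}\|Z(\cdot+h)-Z\|_{L^4(\RR;\HH^s)}.
\]
H\"older's inequality gives $[Z]_{s,J}\lec\Lambda(Z)|J|^{1/4}$.

Assume first that $\|g\|\le1$. The first term has bounded mean by Kolmogorov's criterion. For $h=2^{-n}$, write
\[
h^{-2}\int\|Z(t+h)-Z(t)\|^4dt=\int_0^1h^{-1}\sum_i\xi_{i,\theta}\,d\theta,
\]
where $\xi_{i,\theta}=\|Z((i+\theta+1)h)-Z((i+\theta)h)\|^4$. At most $2^n+1$ terms are nonzero. By the Burkholder--Davis--Gundy inequality, each has conditional mean at most $Ch^2$, given the past, and second moment at most $Ch^4$. By orthogonality of martingale differences, the expression is at most $C$ plus a random variable with $L^2$ norm at most $C2^{-n/2}$. We sum over $n$, and we treat general $h$ by binary expansion. This gives $\EE\Lambda(Z)\le C$.

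In general, let $g^n=g\mathbf 1_{\{2^{n-1}<\|g\|\le2^n\}}$ for $n\in\ZZ$. This integrand vanishes before the first time at which $\|g\|>2^{n-1}$. Apply the bounded case from that time on, on the event that it occurs. The integral $Z^n$ of $g^n$ then satisfies $\EE\Lambda(Z^n)\le C2^n\PP(\sup\|g\|>2^{n-1})$. Summing over $n$ completes the proof.
\end{proof}

By truncation of $g$, almost surely $[Z]_{s,J}\le\Lambda|J|^{1/4}$ with some finite $\Lambda$ on every bounded interval on which $g$ is bounded in $\HH^s$. In particular, $t\mapsto[Z]_{s,[0,t]}$ is then continuous and adapted.

We call data or solutions \emph{regular} if $\partial u\in H^2$, continuously in time.

\begin{Lemma}[Regular solutions]\label{Lreg}
For regular $\FF_0$-measurable data in $\XX$, there is a maximal regular solution on $[0,\tau^*)$, with $\tau^*>0$. It satisfies \eqref{energy} with $\Sigma=\emptyset$. Almost surely on $\{\tau^*<\infty\}$, there are no $E$, $K$, and $t_0<\tau^*$ such that $u$ is $(E,K)$-controlled on $[t_0,t]$ for all $t\in(t_0,\tau^*)$.
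\end{Lemma}

\begin{proof}
For the unknown $(u-P_{\le0}u_{\rm in},\partial_tu)\in H^3\times H^2$, the problem \eqref{SWM} is a semilinear equation with locally Lipschitz coefficients. So it has a unique maximal $\RR^d$-valued solution; see \cite[Chapter~7]{DZ}.

We check that $u$ stays on $M$. Let $\pi$ be the nearest point projection onto $M$, and let $\nu(p)=p-\pi(p)$. As long as $u$ is near $M$, the function $r=\nu(u)$ solves
\[
\Box r=d^2\nu(u)(\partial^\alpha u,\partial_\alpha u)+d\nu(u)\bigl(\Gamma_\ell(u)Q(u^\ell,u)+f+\sigma\dot W\bigr).
\]
By \eqref{A2} and the definition of $\Gamma$, the drift and the noise coefficient vanish if $(u,\partial u)$ is replaced with $(\pi(u),\partial\pi(u))$. Since $u=\pi(u)+r$, they are $O(|r|+|\partial r|)$ while $\partial u$ is bounded. As $r[0]=0$, the energy estimate and Gr\"onwall's lemma give $r=0$. Now \eqref{energy} follows from It\^o's formula.

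By the Gagliardo--Nirenberg inequality, the $H^2$ norm of the drift and the squared $H^2$ norm of $\sigma$ are bounded by
\[
C(1+\|\partial u\|_{L^\infty}^3)(1+\|\partial u\|_{H^2})\qquad\text{and}\qquad C(1+\|\partial u\|_{L^\infty}^2)(1+\|\partial u\|_{H^2}^2),
\]
respectively. Hence
\[
\bigl(1+\|\partial u(t)\|_{H^2}^2\bigr)\exp\Bigl(-C\int_0^t(1+\|\partial u\|_{L^\infty}^3)\,ds\Bigr)
\]
is a nonnegative local supermartingale. So $\int_0^{\tau^*}\|\partial u\|_{L^\infty}^3dt=\infty$ almost surely on $\{\tau^*<\infty\}$.

Consider a path that is controlled on $[t_0,t]$ for all $t<\tau^*$. Its energy is bounded, so $[Z]_1$ is bounded, by Lemmas~\ref{Lcoef} and~\ref{Lmart}. Since $u[t_0]$ is regular, \eqref{env} with $s=1$ shows that $\nabla u$ is bounded in $H^{2/5}$. The same two lemmas now bound $[Z]_{7/5}$. Then \eqref{env} gives $\|u_k\|_{S[t_0,t]}\le C2^{-(9/10-\delta)k}$, uniformly in $t<\tau^*$. By \eqref{lin}, we get $\partial u\in L^5(t_0,\tau^*;L^\infty)$, which is a contradiction.
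\end{proof}

\begin{Lemma}[A local solution in the energy space]\label{Lloc}
For $\FF_0$-measurable data in $\XX$, there are a stopping time $\theta>0$ and a solution $u\in S[0,\theta]$ that satisfies \eqref{energy} with $\Sigma=\emptyset$. Almost surely, $u$ is the limit in $S[0,\theta]$ of regular solutions with mollified data.
\end{Lemma}

\begin{proof}
Partition $\Omega$ into countably many $\FF_0$-measurable sets on which
\begin{equation}\label{EK}
\En(0)<E,\qquad\|P_{>K}\partial u(0)\|_{L^2}<\eta(E)
\end{equation}
hold with fixed $E$ and $K$. We work on one of these sets. Let $\varrho_r$ be a mollifier supported in the ball of radius $r$. By Poincar\'e's inequality, $\varrho_r*u_{\rm in}$ approaches $M$ uniformly as $r\to0$, as in \cite{SU}. Thus the data
\[
\bigl(\pi(\varrho_r*u_{\rm in}),\ d\pi(\varrho_r*u_{\rm in})\,\varrho_r*v_{\rm in}\bigr)
\]
are regular, and their difference from $u[0]$ tends to zero in $H^1\times L^2$. Choose $\FF_0$-measurable radii $r_n\to0$, $n\ge0$, so that this difference is at most $2^{-n}$ and \eqref{EK} persists. Denote by $u^n$, $\tau_n^*$, and $Z^n$ the corresponding regular solutions, lifespans, and martingales.

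Write $[\,\cdot\,]_t$ for $[\,\cdot\,]_{3/4,[0,t]}$. Fix a small $\gamma'\le\gamma$, and let $\theta_n$ be the first time at which
\[
\lambda_n(t)=t+[Z^0]_t+\sum_{i<n}[Z^{i+1}-Z^i]_t
\]
equals $\gamma'$. Until that time, $u^0,\dots,u^n$ are $(E,K)$-controlled. So Lemma~\ref{Lreg} shows that $\theta_n<\min_{i\le n}\tau_i^*$. The stopping times $\theta_n$ decrease to a stopping time $\theta$.

For $t\le\gamma'$ and $i<n$, let $X_i=\EE[Z^{i+1}-Z^i]_{t\wedge\theta_n}$, which is at most $\gamma'$. Lemma~\ref{Lmart}, Lemma~\ref{Lcoef}, and \eqref{lip} give
\begin{equation}\label{contr}
X_i\le Ct^{1/4}\,\EE\sup_{s\le t\wedge\theta_n}|(u^{i+1}-u^i)(s)|_*\le Ct^{1/4}(2^{-i}+X_i).
\end{equation}
For small $\gamma'$, this implies $X_i\le Ct^{1/4}2^{-i}$. Also, $\EE[Z^0]_{t\wedge\theta_n}\le Ct^{1/4}$. Hence
\[
\PP(\theta_n\le t)\le\frac{\EE\lambda_n(t\wedge\theta_n)}{\gamma'}\le\frac{Ct^{1/4}}{\gamma'},
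\]
uniformly in $n$. It follows that $\theta>0$ almost surely.

On $[0,\theta]$ we have $\sum_i[Z^{i+1}-Z^i]_\theta\le\gamma'$. By \eqref{lip}, the sequence $u^n$ is Cauchy in $Y$ and uniformly Cauchy in $|\cdot|_*$. Since $\partial u^n(0)$ converges in $L^2$, estimate \eqref{env} with $s=3/4$ shows that $\sum_{k>k_0}\|u^n_k\|_S^2\to0$ as $k_0\to\infty$, uniformly in $n$. Therefore $u^n$ converges in $S[0,\theta]$, and $\partial u^n$ converges in $C([0,\theta];L^2)$. This suffices to pass to the limit in \eqref{weak}, in \eqref{energy}, and in the constraints defining $\XX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We begin with uniqueness, since it is used in the construction. Let $u$ and $u'$ be admissible solutions on $[0,\tau]$ with the same data, and let
\[
\tau'=\tau\wedge\inf\{t:u[t]\ne u'[t]\}.
\]
By weak continuity, $u[\tau']=u'[\tau']$. We take $\tau'$ as the new origin of time, and we restrict to an initial event on which \eqref{EK} holds. Let $\theta$ be the minimum of $\tau$ and the first time at which $t+[Z]_t+[Z']_t=\gamma'$. Both solutions are controlled on $[0,\theta]$. As in \eqref{contr},
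\[
\EE[Z-Z']_\theta\le C(\gamma')^{1/4}\,\EE[Z-Z']_\theta<\infty .
\]
For small $\gamma'$, this forces $Z=Z'$ on $[0,\theta]$, and then $u=u'$ there by \eqref{lip}. Since $\theta>0$ whenever the remaining interval is nontrivial, we conclude that $\tau'=\tau$ almost surely.

For existence, fix $T>0$. By localization, we may assume that $\En(0)$ is bounded. Let $\mathcal T$ be the family of stopping times $\tau\le T$ for which there is a solution on $[0,\tau]$ that has a finite set $\Sigma$ and satisfies (i) and (ii). Such solutions are admissible. By uniqueness, $\mathcal T$ is closed under taking maxima. So there are $\tau_i\in\mathcal T$ increasing to the essential supremum $\bar\tau$ of $\mathcal T$, and the corresponding solutions extend one another. From \eqref{energy}, the Burkholder--Davis--Gundy inequality, and Gr\"onwall's lemma, we get
\[
\EE\Bigl[\sup_{t\le\tau_i}\En(t)+\sum_{s\in\Sigma,\,s\le\tau_i}\mathsf e_s\Bigr]\le C,
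\]
uniformly in $i$. By \eqref{quantum}, there are almost surely only finitely many singular times before $\bar\tau$.

We claim that $\bar\tau\in\mathcal T$. It suffices to consider the event where $\tau_i<\bar\tau$ for all $i$. As $t\uparrow\bar\tau$, every integral in \eqref{weak} and \eqref{energy} converges. Thus $\En(\bar\tau-)$ exists, $u(t)-u_{\rm in}$ converges in $L^2$, and $\partial u(t)$ converges weakly in $L^2$. The limit $u[\bar\tau]$ belongs to $\XX$, because the constraint on $\partial_tu$ is linear with strongly convergent coefficients. By the weak convergence,
\[
\mathsf e:=\En(\bar\tau-)-\En(\bar\tau)=\lim_{t\uparrow\bar\tau}\|\partial u(t)-\partial u(\bar\tau)\|_{L^2}^2 .
\]
Let $E=\En(\bar\tau-)+1$. If $\mathsf e\ge\eta(E)^2/4$, we add $\bar\tau$ to $\Sigma$. Otherwise, choose $K$ with $\|P_{>K}\partial u(\bar\tau)\|_{L^2}\le\eta(E)/2$. For $t_0$ close to $\bar\tau$, the first two conditions in \eqref{control} hold, and so does the third, by Lemma~\ref{Lmart}. Proposition~\ref{P1} then gives $u\in S[t_0,\bar\tau]$, and hence $\mathsf e=0$. In both cases, (i) and (ii) hold on $[0,\bar\tau]$. This proves the claim.

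Now apply Lemma~\ref{Lloc} at the time $\bar\tau$. It shows that $(\bar\tau+\theta)\wedge T\in\mathcal T$ for some $\theta>0$. Therefore $\bar\tau=T$. Since $T$ is arbitrary, we obtain the global solution.

Finally, let the data be regular. By uniqueness, $u$ agrees with the regular solution on $[0,\tau^*)$. If $\tau^*<\inf\Sigma$, then $\partial u$ is continuous in $L^2$ at $\tau^*$. So $u$ is controlled on $[t_0,t]$ for some $E$, $K$, $t_0<\tau^*$ and all $t\in(t_0,\tau^*)$. By Lemma~\ref{Lreg}, this event is null, and (iii) follows.
\end{proof}

\section{Locally finite energy data and singular points}\label{sec5}

In this section we localize Theorem~\ref{T1} in space. The cone over a ball $B=B(x_0,r)$ is the set $\{t\ge0,\ |x-x_0|+t<r\}$.

\begin{Lemma}[Finite speed of propagation]\label{Lcone}
Let $u$ and $u'$ be given by Theorem~\ref{T1} for two sets of coefficients that agree for $x\in B$. Then $u=u'$ in the cone over $B$, almost surely on the event that the data agree on $B$.
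\end{Lemma}

\begin{proof}
For regular solutions, this follows from the usual local energy estimate for the difference. In general, let $\tau\le r$ be the infimum of the times at which $u[t]$ and $u'[t]$ differ on $B(x_0,r-t)$. By weak continuity, they agree at time $\tau$. On $\{\tau<r\}$, apply Lemma~\ref{Lloc} to both solutions at time $\tau$, with the same radii $r_n$. The mollified data agree on $B(x_0,r-\tau-r_n)$, so the regular solutions agree in the corresponding cones. Passing to the limit and using uniqueness, we see that $u=u'$ in the cone for a positive time after $\tau$. Hence $\tau=r$.
\end{proof}

Data on a ball can be extended to data in $\XX$ with at most twice the energy. We reflect $u$ by inversion in the boundary circle, and we extend $\partial_tu$ by zero.

\begin{Theorem}[Locally finite energy and nondecaying noise]\label{T2}
Assume \eqref{A1}--\eqref{A2} with $\rho\equiv1$. Let $(u_{\rm in},v_{\rm in})\in H^1_{\rm loc}\times L^2_{\rm loc}$ be $\FF_0$-measurable, with $u_{\rm in}\in M$ and $v_{\rm in}\in T_{u_{\rm in}}M$. There is a unique adapted process $u$ on $[0,\infty)\times\RR^2$ with the following property. Whenever data and coefficients as in Theorem~\ref{T1} agree with the given ones on a ball, their solution equals $u$ in the cone over that ball. The process $u$ satisfies \eqref{weak}. It is periodic in $x$ if the data and the coefficients are.
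\end{Theorem}

\begin{proof}
For each $n$, extend the data from $B(0,n)$, and multiply $f$ and $\sigma$ by a smooth cutoff in $x$ that equals one on this ball. By Lemma~\ref{Lcone}, the solutions given by Theorem~\ref{T1} are consistent in the cones over $B(0,n)$. These cones exhaust $[0,\infty)\times\RR^2$, so they define $u$. The same lemma gives the stated property. The property determines $u$ and is invariant under translation by a period, which gives periodicity.
\end{proof}

Theorem~\ref{T2} covers the equation on a flat torus. It also covers the noise $g(u)\dot{\mathcal W}$, where $g$ is a smooth vector field on $M$ and $\mathcal W$ is a spatially homogeneous Wiener process whose spectral measure has moments of all orders. We end by showing that, at each singular time, local compactness fails at only finitely many points.

\begin{Theorem}[Singular points]\label{T3}
There is $\eps_0>0$, depending only on $M$, such that the solution in Theorem~\ref{T1} has the following property almost surely. For each $t\in\Sigma$ there is a set $X_t\subset\RR^2$, with at most $\mathsf e_t/\eps_0$ points, such that $\partial u(s)\to\partial u(t)$ in $L^2_{\rm loc}(\RR^2\setminus X_t)$ as $s\to t$.
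\end{Theorem}

\begin{proof}
Let $\eps_0=\eta(2)^2/16$. By \eqref{quantum}, a solution has no singular time as long as its energy is at most $3\eps_0$.

Fix $T>0$ and a ball $B$ with rational center and radius. Let $t_0\in2^{-n}\ZZ\cap[0,T]$. On the event $\int_B|\partial u(t_0)|^2\le\eps_0$, let $\tilde u$ be the solution started at $t_0$ from the extension of $u[t_0]|_B$. Its initial energy is at most $2\eps_0$. By \eqref{energy} and the fourth moment bound for the stopped martingale, its energy reaches $3\eps_0$ within time $2^{1-n}$ with probability at most $C2^{-2n}$. There are $O(2^n)$ values of $t_0$. By the Borel--Cantelli lemma, the following holds almost surely for all $T$ and $B$: for large $n$, each of these solutions has $\partial\tilde u\in C([t_0,t_0+2^{1-n}];L^2)$.

Given $t\in\Sigma$, let $t_n$ be the largest point of $2^{-n}\ZZ$ below $t$. Along a subsequence, $|\partial u(t_n)-\partial u(t)|^2dx$ converges vaguely to a measure $\mu$ of mass at most $\mathsf e_t$. Then $|\partial u(t_n)|^2dx$ converges to $\mu+|\partial u(t)|^2dx$. Let $X_t$ be the set of atoms of $\mu$ with mass at least $\eps_0$. If $x\notin X_t$, there is a rational ball $B\ni x$ with $\int_B|\partial u(t_n)|^2\le\eps_0$ for all large $n$ in the subsequence. For such $n$, Lemma~\ref{Lcone} shows that $u=\tilde u$ near $(t,x)$. Hence $\partial u$ is continuous at time $t$ in $L^2$ of a neighborhood of $x$.
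\end{proof}

\end{document}
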